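\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_{2}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\Gamma}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Stiefel--Whitney classes of arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

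\begin{abstract}
By a theorem of Sullivan, a closed hyperbolic manifold has a stably parallelizable finite cover.
We study what remains of this for other locally symmetric spaces.
We prove that every arithmetic manifold has a finite cover on which the Stiefel--Whitney class $w_{i}$
vanishes for all $i$ not divisible by $4$. In particular, it is virtually spin.
The condition on $i$ is optimal: for each $m$ we find a closed irreducible arithmetic manifold
whose class $w_{4m}$ survives in every finite cover.
We also show that, for large odd $n$, no finite manifold cover of
$\SL_{n}(\Z)\backslash \SL_{n}(\R)/\SO(n)$ is stably parallelizable,
although all its Stiefel--Whitney and Pontryagin classes vanish virtually.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

An orientable hyperbolic manifold need not be spin (\cite{LR}, \cite{MRS}),
and it can have nonzero Stiefel--Whitney classes in high degree (\cite{RS}, \cite{Ch}).
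These classes disappear in a finite cover.
Indeed, Deligne and Sullivan \cite{DS} proved that a flat complex vector bundle over a finite complex
becomes trivial on a finite cover, and Sullivan \cite{Sul} went on to show that
closed hyperbolic manifolds are virtually stably parallelizable.
In this article we ask whether the other locally symmetric manifolds are virtually spin,
and more generally in which degrees their Stiefel--Whitney classes must vanish virtually.
We answer both questions for arithmetic manifolds.

Let $X$ be a symmetric space of noncompact type and $\G$ a torsion-free lattice in its isometry group.
We call $M=\G\backslash X$ a \textit{locally symmetric manifold},
and an \textit{arithmetic manifold} when $\G$ is arithmetic.
It need not be compact.
Sullivan's theorem cannot hold for $M$ as it stands,
since the rational Pontryagin classes are often nonzero (\cite{Ts}).
What the method of Deligne and Sullivan gives is a tangential map
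from a finite cover of $M$ to the compact dual of $X$ (Okun \cite{Ok}).
This kills the classes that vanish on the compact dual,
but the compact dual is frequently not even spin.
Our main result holds regardless of the compact dual.

\begin{theorem}[\S \ref{ssec: arithmetic}]\label{thm: main}
Every arithmetic manifold has a finite cover $M'$ such that
$w_{i}(M')=0$ for all $i\not\equiv 0 \bmod 4$.
In particular, every arithmetic manifold is virtually spin.
\end{theorem}

The cover is given by an explicit congruence condition.
A group of isometries of an integral quadratic lattice $L$ carries two real vector bundles $V^{\pm}$,
the positive and negative parts of the flat bundle with fiber $L_{\R}$.
We prove the vanishing for these bundles at any level divisible by $8$ and
by the primes dividing $\det L$ (Theorem \ref{thm: orthogonal}).
Theorem \ref{thm: main} is the case of the Killing form.
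Some consequences are the following (\S \ref{ssec: examples}).
\begin{itemize}
\item Every locally symmetric manifold is virtually spin, except possibly when a finite cover has
a direct factor which is a non-arithmetic complex hyperbolic manifold of even complex dimension.
\item On a finite cover of any Hermitian arithmetic manifold, all the Chern classes $c_{2i+1}$ are divisible by $2$.
\item On an orthogonal modular variety of the above level, all Stiefel--Whitney classes vanish.
\end{itemize}
We do not know whether the exception in the first statement is necessary.

No further degree can be added to Theorem \ref{thm: main}.

\begin{theorem}[\S \ref{sec: sharp}]\label{thm: sharp}
For every $m\geq 1$ there is a closed irreducible Hermitian arithmetic manifold $M$ such that
$w_{4}(M'), w_{8}(M'), \dots, w_{4m}(M')$ are all nonzero for every finite cover $M'$ of $M$.
\end{theorem}

Thus a positive integer $i$ has the property that $w_{i}$ vanishes virtually on all arithmetic manifolds
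if and only if $4\nmid i$.

One might still expect Sullivan's theorem to hold whenever
the Stiefel--Whitney and Pontryagin classes give no obstruction.
The basic test case is $\SL_{n}(\Z)$, for which the tangent bundle is stably flat.
There the expectation fails.
Recall that a real vector bundle is \textit{string} if it has a spin structure
whose characteristic class $p_{1}/2$ in integral cohomology is zero.
Stably trivial bundles are string.

\begin{theorem}[\S \ref{sec: SL}]\label{thm: SL}
There is an integer $n_{0}$ such that the following holds for every $n\geq n_{0}$
and every torsion-free subgroup $\G<\SL_{n}(\Z)$ of finite index.
Put $M=\G\backslash \SL_{n}(\R)/\SO(n)$.
\begin{enumerate}
\item The flat bundle on $M$ with fiber $\R^{n}$ is not string.
\item If $n$ is odd, $M$ is not string, and hence not stably parallelizable.
\end{enumerate}
On the other hand, all Stiefel--Whitney classes and all integral Pontryagin classes
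of the flat bundle and of the tangent bundle vanish on a finite cover of $M$.
\end{theorem}

So the Deligne--Sullivan theorem is false for real bundles even when the holonomy is integral.
For general real holonomy its failure is due to Millson \cite{Mil},
whose obstruction is $w_{2}$ and is therefore not available here.

Let us describe the closest earlier work.
In degree $2$, virtual vanishing means that a finite-index subgroup lifts to a double cover of the Lie group.
Such lifts are supplied by the metaplectic cover (\cite{De2}, \cite{PR1}),
and the case $i=2$ of Theorem \ref{thm: main} could also be extracted from that theory.
In the Hermitian case this is the familiar existence of multiplier systems of half-integral weight.
For certain ball quotients, stronger divisibility of $c_{1}$ was proved by Hill \cite{Hi} and Stover--Toledo \cite{ST}.
The limitations in degree $2$ were found by Deligne \cite{De1} and Millson \cite{Mil},
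and their argument is an input to Theorem \ref{thm: sharp}.
We know of no earlier form of the three theorems in degree $\geq 4$.

To treat all degrees at once, we use the \'etale Stiefel--Whitney classes of quadratic bundles (\cite{Ja}, \cite{EKV}).
They lie in the tensor product of the cohomology of $\G$ with that of $\Spec \Z[1/N]$.
At the primes dividing $N$ they are constant, by a rigidity argument in the style of Suslin \cite{Sus2}.
The reciprocity law for the Brauer group then controls their three lowest coefficients at the real place.
The number $4$ appears as the order of $1+\rho$ in $\F[\rho]/(\rho^{3})$.
A product formula of a similar nature, for linear groups and spherical fibrations, is due to Clausen \cite{Cl}.
For Theorem \ref{thm: SL} we show that the symbol $\{-1,-1,-1\}\in K_{3}(\Z)$
is carried by every congruence subgroup.
The comparison between congruence subgroups and $K$-theory used there follows Calegari \cite{Ca}
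and rests on a theorem of Iwasa \cite{Iw}.

The sections are arranged as follows.
In \S \ref{sec: etale} we construct the \'etale classes and compute them at each place.
In \S \ref{sec: vanishing} we prove Theorem \ref{thm: main}.
Theorems \ref{thm: sharp} and \ref{thm: SL} are proved in \S \ref{sec: sharp} and \S \ref{sec: SL},
each of which can be read independently of the other sections.

Unless coefficients are displayed, cohomology is taken with coefficients in $\F$,
and for schemes it is \'etale cohomology.
We abbreviate $H^{*}(\Spec A)$ to $H^{*}(A)$.
A \textit{quadratic lattice} is a finitely generated free $\Z$-module
with a nondegenerate symmetric $\Z$-valued bilinear form.
We write $w=1+w_{1}+w_{2}+\cdots$ for the total Stiefel--Whitney class.


\section{\'Etale Stiefel--Whitney classes}\label{sec: etale}

In this section we fix a quadratic lattice $L$ of signature $(a,b)$ and rank $n=a+b$,
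a positive even integer $N$ divisible by every prime factor of $\det L$,
and a subgroup $\G<\Or(L)$.
We put $R=\Z[1/N]$.
The map
\begin{equation*}
B\G \to B\Or(a,b) \simeq B\Or(a)\times B\Or(b)
\end{equation*}
defines real vector bundles $V^{+}$ and $V^{-}$ on $B\G$, of ranks $a$ and $b$.
They are the summands in any orthogonal splitting of the flat bundle with fiber $L_{\R}$
into a positive-definite and a negative-definite subbundle.

\subsection{Construction}\label{ssec: construction}

The classes below are standard (cf.~\cite{Ja}, \cite{EKV}).
We give the construction in the form needed for \S \ref{ssec: real}.
For a simplicial scheme $S_{\bullet}$ we will use the spectral sequence
\begin{equation}\label{eqn: simplicial}
E_{1}^{m,j}=H^{j}(S_{m}) \Rightarrow H^{m+j}(S_{\bullet}).
\end{equation}

Let $G$ be the orthogonal group scheme of $L_{R}$ and $B_{\bullet}G$ its nerve, so that $B_{m}G=G^{m}$.
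Let $U\subset \mathbb{P}(L_{R})$ be the complement of the quadric $(x,x)=0$,
and $\tilde{U}$ the affine quadric $(x,x)=1$.
Then $\tilde{U}\to U$ is a $G$-equivariant \'etale double cover.
The action of $G$ on $U$ defines a simplicial scheme $U_{\bullet}$ with $U_{m}=G^{m}\times U$
and a projection $\pi\colon U_{\bullet}\to B_{\bullet}G$.
The double cover defines a class $h\in H^{1}(U_{\bullet})$.

Choose an orthogonal decomposition $L_{\R}=L^{+}\oplus L^{-}$ into definite subspaces, and put
\begin{equation*}
W=L^{+}\oplus \sqrt{-1}\,L^{-} \subset L_{\C}.
\end{equation*}
This is a positive-definite real form of $L_{\C}$, and
\begin{equation*}
\tilde{U}(\C)=\{\, x+\sqrt{-1}\,y \mid x,y\in W,\ |x|^{2}-|y|^{2}=1,\ (x,y)=0 \,\}.
\end{equation*}
Shrinking $y$ to $0$ and rescaling $x$ retracts this space onto the unit sphere of $W$, compatibly with $\pm 1$.
Hence the inclusion
\begin{equation}\label{eqn: retract}
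\mathbb{P}(W)=\R P^{n-1}\hookrightarrow U(\C)
\end{equation}
is a homotopy equivalence, and $h$ restricts to $w_{1}$ of the tautological line bundle.

Since $2\det L$ is invertible in $R$, the scheme $U$ is the complement of a smooth relative divisor
in a smooth proper $R$-scheme.
So the higher direct images of $\F$ under $U\to \Spec R$ are locally constant and commute with base change.
By \eqref{eqn: retract} they are trivialized by $1,h,\dots,h^{n-1}$.
It follows that the map
\begin{equation*}
(1,h,\dots,h^{n-1})\colon \bigoplus_{j=0}^{n-1}\F[-j]\to R\pi_{*}\F
\end{equation*}
is an isomorphism on each $G^{m}$, and hence on $B_{\bullet}G$.
Thus $H^{*}(U_{\bullet})$ is free over $H^{*}(B_{\bullet}G)$ on these powers of $h$.
We define $\omega_{i}\in H^{i}(B_{\bullet}G)$ by the relation
\begin{equation}\label{eqn: relation}
h^{n}+\omega_{1}h^{n-1}+\cdots+\omega_{n}=0.
\end{equation}

For an $R$-algebra $A$, let $B\G_{A}$ be the simplicial scheme whose $m$-th term is
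the disjoint union of copies of $\Spec A$ indexed by $\G^{m}$.
Its cohomology is that of $\G$ with coefficients in the \'etale cochain complex of $\Spec A$, with trivial action.
We only use $A=R$, $\R$ and $\Q_{p}$, for which every $H^{j}(A)$ is finite.
The cup product then gives an isomorphism
\begin{equation*}
H^{*}(\G)\otimes H^{*}(A)\simeq H^{*}(B\G_{A}).
\end{equation*}
The inclusion $\G\subset G(R)$ defines a morphism $B\G_{A}\to B_{\bullet}G$.
We write
\begin{equation*}
\omega_{A}\in H^{*}(\G)\otimes H^{*}(A)
\end{equation*}
for the pullback of $1+\omega_{1}+\cdots+\omega_{n}$.
By construction, $\omega_{\R}$ and $\omega_{\Q_{p}}$ are the images of $\omega_{R}$.

\subsection{The real place}\label{ssec: real}

Let $C_{2}=\mathrm{Gal}(\C/\R)$ and let $\varepsilon$ be the nontrivial real line bundle on $BC_{2}$.
We have $H^{*}(\R)=H^{*}(C_{2})=\F[\rho]$ with $\rho=w_{1}(\varepsilon)$.

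\begin{proposition}\label{prop: real}
In $H^{*}(\G)[\rho]$ we have
\begin{equation*}
\omega_{\R}=w(V^{+})\cdot\sum_{j=0}^{b}w_{j}(V^{-})(1+\rho)^{b-j}.
\end{equation*}
\end{proposition}

\begin{proof}
We pull back $U_{\bullet}$ to $B\G_{\R}$.
By descent along $\Spec\C\to\Spec\R$ and the comparison theorem (cf.~\cite{Cox}),
the cohomology of this pullback is the Borel equivariant cohomology of $U(\C)$ for $\G\times C_{2}$,
where $C_{2}$ acts by complex conjugation.
The class $h$ is that of the equivariant double cover $\tilde{U}(\C)\to U(\C)$.

The action on this cover extends to the Lie group $\Or(a,b)\times C_{2}$.
So it suffices to find the relation \eqref{eqn: relation} in the equivariant cohomology for this group,
or equivalently for its maximal compact subgroup $\Or(L^{+})\times\Or(L^{-})\times C_{2}$.
The latter preserves $W$, and conjugation acts by $1$ on $L^{+}$ and by $-1$ on $\sqrt{-1}\,L^{-}$.
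By \eqref{eqn: retract} we may replace $U(\C)$ with $\mathbb{P}(W)$.
The Borel construction is then the projective bundle of the vector bundle associated to $W$,
and \eqref{eqn: relation} is the usual defining relation for its Stiefel--Whitney classes.
On $B\G\times BC_{2}$ this vector bundle is $V^{+}\oplus(V^{-}\otimes\varepsilon)$,
whose total class is the one stated.
\end{proof}

\subsection{The $p$-adic places}\label{ssec: p-adic}

For a profinite set $T$, let $C(T)$ be the ring of continuous functions $T\to\Q_{p}$,
and $C^{\infty}(T)$ the subring of locally constant functions.

\begin{lemma}\label{lem: rigidity}
The map $H^{*}(C^{\infty}(T))\to H^{*}(C(T))$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $T'$ range over the open and closed subsets of $T$.
The presheaves $T'\mapsto H^{j}(C^{\infty}(T'))$ and $T'\mapsto H^{j}(C(T'))$
turn finite disjoint unions into products, so they define sheaves on $T$.
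It is enough to compare their stalks at a point $t$.
\'Etale cohomology commutes with filtered colimits of rings.
Hence the stalks are $H^{j}(\Q_{p})$ and $H^{j}(\mathcal{O}_{t})$,
where $\mathcal{O}_{t}$ is the ring of germs of continuous functions at $t$.
This ring is local with residue field $\Q_{p}$.
It is henselian, because a simple root of a monic polynomial over $\Q_{p}$
extends to a continuous function of the nearby coefficients.
A henselian local ring has the same cohomology as its residue field,
so $H^{j}(\Q_{p})\to H^{j}(\mathcal{O}_{t})$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lem: continuous}
Let $K<G(\Q_{p})$ be a compact subgroup containing $\G$.
Then $\omega_{\Q_{p}}$ lies in the image of $H^{*}_{\mathrm{cont}}(K)\otimes H^{*}(\Q_{p})$.
\end{lemma}

\begin{proof}
Regular functions on $G^{m}$ restrict to continuous functions on $K^{m}$,
and these can be evaluated on $\G^{m}$.
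This gives a factorization
\begin{equation*}
B\G_{\Q_{p}}\to \Spec C(K^{\bullet})\to B_{\bullet}G.
\end{equation*}
We have $C^{\infty}(K^{m})=\varinjlim C((K/K')^{m})$,
where $K'$ runs over the open normal subgroups of $K$.
By Lemma \ref{lem: rigidity} and \eqref{eqn: simplicial},
the projections $\Spec C(K^{\bullet})\to B(K/K')_{\Q_{p}}$ induce an isomorphism
\begin{equation*}
\varinjlim H^{*}(K/K')\otimes H^{*}(\Q_{p}) \simeq H^{*}(\Spec C(K^{\bullet})).
\end{equation*}
The composite $B\G_{\Q_{p}}\to B(K/K')_{\Q_{p}}$ is induced by $\G\to K/K'$, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop: p-adic}
Suppose that $p$ is odd and $\G$ acts trivially on $L/pL$,
or that $p=2$ and $\G$ acts trivially on $L/8L$.
Then $\omega_{\Q_{p}}\in H^{0}(\G)\otimes H^{*}(\Q_{p})$.
\end{proposition}

\begin{proof}
Let $K(p^{r})$ be the group of isometries of $L\otimes\Z_{p}$ which are congruent to the identity modulo $p^{r}$.
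When $p$ is odd, $K(p)$ is a pro-$p$ group and has no mod $2$ cohomology in positive degree.
We conclude by Lemma \ref{lem: continuous}.

Let $p=2$, and let $\mathfrak{l}$ be the Lie algebra of skew-adjoint endomorphisms of $L\otimes\Z_{2}$.
For $r\geq 2$, the exponential and the logarithm are inverse bijections between $2^{r}\mathfrak{l}$ and $K(2^{r})$.
Therefore $K(4)$ is torsion-free, $K(8)$ is the set of its squares, and $K(16)$ is the set of its fourth powers.
Since $[K(4),K(4)]\subset K(16)$, the compact $2$-adic analytic group $K(4)$ is uniform.
By Lazard's theorem (\cite{La} V.2.2, see also \cite{SW}),
the continuous mod $2$ cohomology of a uniform pro-$2$ group is the exterior algebra on $H^{1}$.
Every homomorphism $K(4)\to\F$ vanishes on $K(8)$, which contains $\G$.
So $H^{i}_{\mathrm{cont}}(K(4))\to H^{i}(\G)$ is zero for $i>0$,
and we apply Lemma \ref{lem: continuous} with $K=K(4)$.
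\end{proof}


\section{The vanishing theorem}\label{sec: vanishing}

We now combine the local computations of \S \ref{sec: etale},
first for orthogonal groups and then for tangent bundles.

\subsection{Orthogonal groups}\label{ssec: orthogonal}

The global input is the following.

\begin{lemma}\label{lem: reciprocity}
Let $N$ be even and $x\in H^{j}(\Z[1/N])$ with $j\leq 2$.
If $x$ vanishes in $H^{j}(\Q_{p})$ for every $p\mid N$, then it vanishes in $H^{j}(\R)$.
\end{lemma}

\begin{proof}
This is clear for $j=0$.
For $j=1$, Kummer theory represents $x$ by a unit $u$ of $\Z[1/N]$.
It has even valuation at every $p\mid N$, so it equals $\pm 1$ up to a square.
As $-1$ is not a square in $\Q_{2}$, we get $x=0$.

For $j=2$, consider the image of $x$ in $H^{2}(\Q)=\mathrm{Br}(\Q)[2]$.
Its local invariant is zero at $p\mid N$ by assumption,
and at $p\nmid N$ because $H^{2}(\Z_{p})=0$.
The sum of all local invariants is zero, so the real invariant is zero as well.
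\end{proof}

\begin{theorem}\label{thm: orthogonal}
Let $L$ be a quadratic lattice, and $N$ a positive integer divisible by $8$ and by every prime factor of $\det L$.
If $\G<\Or(L)$ acts trivially on $L/NL$, then $w(V^{+})w(V^{-})=1$ in $H^{*}(\G)$, and
\begin{equation*}
w_{i}(V^{+})=w_{i}(V^{-})=0 \qquad \textrm{for all } i\not\equiv 0 \bmod 4.
\end{equation*}
\end{theorem}

\begin{proof}
Expand the part of $\omega_{R}$ lying in $H^{>0}(\G)\otimes H^{j}(R)$
with respect to a basis of $H^{>0}(\G)$.
By Proposition \ref{prop: p-adic}, its coefficients vanish in $H^{j}(\Q_{p})$ for all $p\mid N$.
When $j\leq 2$, they vanish in $H^{j}(\R)$ by Lemma \ref{lem: reciprocity}.
So $\omega_{\R}$ is congruent modulo $\rho^{3}$ to its part in $H^{0}(\G)[\rho]$.
By Proposition \ref{prop: real} this reads
\begin{equation}\label{eqn: key}
w(V^{+})\cdot\sum_{j}w_{j}(V^{-})(1+\rho)^{b-j}\equiv(1+\rho)^{b} \mod \rho^{3}.
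\end{equation}
Setting $\rho=0$ gives $w(V^{+})w(V^{-})=1$.
We multiply \eqref{eqn: key} by $w(V^{-})(1+\rho)^{-b}$ and take the part in $H^{j}(\G)[\rho]$. The result is
\begin{equation*}
w_{j}(V^{-})\cdot\bigl((1+\rho)^{-j}-1\bigr)\equiv 0 \mod \rho^{3}.
\end{equation*}
The unit $1+\rho$ of $\F[\rho]/(\rho^{3})$ has order $4$.
Hence $w_{j}(V^{-})=0$ unless $4\mid j$.
The inverse $w(V^{+})$ of $w(V^{-})$ is then also concentrated in degrees divisible by $4$.
\end{proof}

\subsection{Arithmetic manifolds}\label{ssec: arithmetic}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By the definition of arithmeticity, after passing to a finite cover we may write $M=\G\backslash X$,
where $X$ is the symmetric space of $\mathbf{G}(\R)$ for a connected adjoint semisimple $\Q$-group $\mathbf{G}$,
and $\G<\mathbf{G}(\Q)$ is a torsion-free arithmetic subgroup.
Here $\mathbf{G}(\R)$ may have compact factors.
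The group $\G$ preserves a $\Z$-lattice $L$ in the Lie algebra $\mathfrak{g}$ of $\mathbf{G}$.
After scaling $L$, the Killing form makes it a quadratic lattice, and $\G<\Or(L)$.

Each point $x\in X$ determines a Cartan decomposition
$\mathfrak{g}_{\R}=\mathfrak{p}_{x}\oplus\mathfrak{k}_{x}$, with the compact factors contained in $\mathfrak{k}_{x}$.
The two summands are orthogonal, and the Killing form is positive-definite on the first
and negative-definite on the second.
The decomposition is $\G$-equivariant, and so is the isomorphism $\mathfrak{p}_{x}\simeq T_{x}X$.
Therefore $TM\simeq V^{+}$ on $M=B\G$.
It remains to take $N$ as in Theorem \ref{thm: orthogonal}
and pass to the kernel of the action of $\G$ on $L/NL$.
\end{proof}

\subsection{Consequences and examples}\label{ssec: examples}

\begin{corollary}
Let $M$ be a locally symmetric manifold, and write a finite cover of $M$ as a product of irreducible ones.
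If no factor is a non-arithmetic complex hyperbolic manifold of even complex dimension,
then $M$ is virtually spin.
\end{corollary}

\begin{proof}
We may assume that $M$ is irreducible.
By the arithmeticity theorems (\cite{Mar}, \cite{Cor}, \cite{GS}),
$M$ is arithmetic, real hyperbolic or complex hyperbolic.
The first case is Theorem \ref{thm: main}, and the second is known (\cite{Sul}, \cite{LR}).
In the third case, let $d$ be the complex dimension.
By Selberg's lemma, a finite-index subgroup of $\pi_{1}(M)$ lifts to $\mathrm{SU}(d,1)$.
On the corresponding cover, the canonical bundle is the $(d+1)$-th power of the tautological line bundle.
So this cover is spin when $d$ is odd.
\end{proof}

\begin{example}
If $M$ is Hermitian, $w_{4i+2}$ is the reduction modulo $2$ of $c_{2i+1}$.
Hence $c_{2i+1}(M')\in 2H^{4i+2}(M';\Z)$ for all $i$ on the cover $M'$ of Theorem \ref{thm: main}.
\end{example}

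\begin{example}
Let $L$ have signature $(a,b)$ with $1\leq a\leq 3$, and let $\G$ be as in Theorem \ref{thm: orthogonal}.
Then $V^{+}$ has rank $<4$, so $w(V^{+})=1$, and therefore $w(V^{-})=1$.
The locally symmetric space of $\G$ has tangent bundle $V^{+}\otimes V^{-}$,
so all its Stiefel--Whitney classes vanish.
The case $a=2$ is that of orthogonal modular varieties.
\end{example}


\section{Degrees divisible by four}\label{sec: sharp}

In this section we prove Theorem \ref{thm: sharp}.
The classes will be detected on products of surfaces,
which we find in every finite cover by means of the congruence subgroup property.

\subsection{Quaternionic groups}\label{ssec: quaternionic}

We fix $m\geq 1$ and a totally real field $k$ of degree $2m+2$.
Let $D$ be a quaternion algebra over $k$ ramified at exactly one real place and one finite place,
and let $I$ be the set of the remaining $2m+1$ real places.
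For $n\geq 1$ let $G_{n}$ be the $k$-group with
\begin{equation*}
G_{n}(k)=\{\, g\in M_{n}(D) \mid {}^{t}\bar{g}\,g=1 \,\}.
\end{equation*}
It is absolutely simple and simply connected of type $C_{n}$.
We have $G_{n}(k_{\sigma})\simeq\Sp_{2n}(\R)$ for $\sigma\in I$, and $G_{n}$ is compact at the last real place.
Fix an order in $D$, and let $\G_{n}<G_{n}(k)$ be the subgroup of matrices with entries in it.
Then $\G_{n}$ is an irreducible arithmetic lattice in $\Sp_{2n}(\R)^{I}$.
It is cocompact because $G_{n}$ is anisotropic.

For $\sigma\in I$, the map $B\G_{n}\to B\Sp_{2n}(\R)\simeq B\mathrm{U}(n)$
defines a complex vector bundle $E_{\sigma}$ of rank $n$.
We put
\begin{equation*}
x_{\sigma}=c_{1}(E_{\sigma}) \bmod 2 \ \in H^{2}(\G_{n}).
\end{equation*}
This is the class of the central extension induced from the connected double cover of $G_{n}(k_{\sigma})$.
If $\G<\G_{n}$ is torsion-free of finite index, the corresponding manifold $M$
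is a compact quotient of a product of Siegel upper half spaces, and
\begin{equation}\label{eqn: tangent}
TM\simeq\bigoplus_{\sigma\in I}\Sym^{2}E_{\sigma}
\end{equation}
as real vector bundles.

\subsection{Relations in degree two}\label{ssec: degree two}

We write $H=G_{2}$.
Let $\A_{f}$ be the ring of finite adeles of $k$, and $\A^{\tau}$ the ring of adeles with the place $\tau$ omitted.
We use two known results.
\begin{itemize}
\item[(M)] For $\tau\in I$, a topological central extension of $H(\A^{\tau})$ by $\R/\Z$
which splits over $H(k)$ is trivial.
This is the vanishing of the metaplectic kernel for a set of places containing a real place
at which the group is not topologically simply connected (\cite{PR1}; see \cite{PR2} Theorem 3).
\item[(C)] The completion of $H(k)$ with respect to the finite-index subgroups of $\G_{2}$ is $H(\A_{f})$.
Indeed, $H$ has type $C_{2}$ and total real rank $\geq 2$,
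so its congruence kernel is central by the work of Rapinchuk and Tomanov,
and $H(k)$ has no proper noncentral normal subgroup (see \cite{PlR} Chapter 9).
The congruence kernel is then trivial by \cite{PR2} Theorems 2 and 3, and strong approximation gives the assertion.
\end{itemize}
The proof of the next proposition is Deligne's argument \cite{De1} (cf.~also \cite{Mil}).

\begin{proposition}\label{prop: relations}
Let $\Delta<\G_{2}$ be a subgroup of finite index and $J$ a subset of $I$.
If $\sum_{\sigma\in J}x_{\sigma}=0$ in $H^{2}(\Delta)$, then $J=\emptyset$ or $J=I$.
\end{proposition}

\begin{proof}
Suppose that there is a place $\tau\in I\setminus J$.
Let $\mathcal{E}_{\infty}$ be the central extension of $\prod_{v\mid\infty,\,v\neq\tau}H(k_{v})$ by $\{\pm 1\}$
obtained as the Baer sum of the connected double covers of the factors indexed by $J$.
Let $\mathcal{E}$ be its pullback to $H(k)$.
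By assumption there is a splitting $s\colon\Delta\to\mathcal{E}$.

Two splittings over the same subgroup differ by a character of order $\leq 2$.
Since $H(k)$ commensurates $\Delta$, every conjugate of $s$ therefore agrees with $s$ on a subgroup of finite index.
So the groups $s(\Delta')$, with $\Delta'$ of finite index in $\Delta$,
form a neighborhood basis of the identity for a group topology on $\mathcal{E}$.
The open subgroup $\{\pm 1\}\times s(\Delta)$ has completion $\{\pm 1\}\times\hat{\Delta}$.
By (C), the completion $\mathcal{E}_{f}$ of $\mathcal{E}$ is thus a topological central extension
of $H(\A_{f})$ by $\{\pm 1\}$, and its pullback to $H(k)$ is $\mathcal{E}$.

The Baer sum of $\mathcal{E}_{\infty}$ and $\mathcal{E}_{f}$ is a central extension of $H(\A^{\tau})$.
Its class on $H(k)$ is twice that of $\mathcal{E}$, which is zero.
By (M) it becomes trivial after pushing out along $\{\pm 1\}\hookrightarrow\R/\Z$.
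If $\sigma\in J$, restriction to $H(k_{\sigma})$ then yields a continuous character
of the connected double cover of $\Sp_{4}(\R)$ which is nontrivial on the kernel of the covering.
A connected semisimple Lie group has no such character. Hence $J=\emptyset$.
\end{proof}

Let $P\subset\F^{I}$ be the subspace of vectors whose coordinates sum to zero.

\begin{corollary}\label{cor: surfaces}
Let $\Delta<\G_{2}$ be of finite index and $\alpha=(\alpha_{\sigma})\in P$.
There are a closed connected surface $\Sigma$ and a map $f\colon\Sigma\to B\Delta$ such that
$\langle f^{*}x_{\sigma},[\Sigma]\rangle=\alpha_{\sigma}$ for all $\sigma\in I$.
\end{corollary}

\begin{proof}
The image of $(x_{\sigma})\colon H_{2}(\Delta;\F)\to\F^{I}$ is the annihilator
of the space of linear relations among the $x_{\sigma}$.
It contains $P$ by Proposition \ref{prop: relations}.
Every class in $H_{2}(\Delta;\F)$ is represented by a closed connected surface, possibly non-orientable.
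\end{proof}

\subsection{Products of surfaces}\label{ssec: products}

\begin{proof}[Proof of Theorem \ref{thm: sharp}]
We show that $w_{4},\dots,w_{4m}$ are nonzero on the manifold $M'$ attached to
any torsion-free subgroup $\G<\G_{4m}$ of finite index.
Under the block diagonal embedding $(G_{2})^{2m}\hookrightarrow G_{4m}$,
the group $\G$ contains $\Delta^{2m}$ for some subgroup $\Delta<\G_{2}$ of finite index.

The dot product on $P$ is alternating, and it is nondegenerate because $|I|$ is odd.
As $\dim P=2m$, we can choose a basis $\alpha_{1},\dots,\alpha_{2m}$ of $P$ such that
$\alpha_{2i-1}\cdot\alpha_{2i}=1$ and all other products of distinct basis vectors are zero.
Take $f_{j}\colon\Sigma_{j}\to B\Delta$ for $\alpha_{j}$ as in Corollary \ref{cor: surfaces}, and consider
\begin{equation*}
f\colon\Sigma_{1}\times\cdots\times\Sigma_{2m}\to(B\Delta)^{2m}\to B\G\simeq M'.
\end{equation*}
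Let $u_{j}$ be the pullback to the product of the generator of $H^{2}(\Sigma_{j})$. Then $u_{j}^{2}=0$.

We fix $\sigma\in I$ and put $y_{j}=\alpha_{j,\sigma}u_{j}$.
A complex vector bundle on a surface is the sum of a line bundle and a trivial bundle.
Hence
\begin{equation*}
f^{*}E_{\sigma}\simeq\mathcal{L}_{1}\oplus\cdots\oplus\mathcal{L}_{2m}\oplus\C^{2m},
\qquad w(\mathcal{L}_{j})=1+y_{j}.
\end{equation*}
The symmetric square consists of the bundles $\mathcal{L}_{i}\otimes\mathcal{L}_{j}$ with $i\leq j$,
of $2m$ copies of each $\mathcal{L}_{j}$, and of a trivial bundle.
We have $w(\mathcal{L}_{j}^{\otimes 2})=1$, $(1+y_{j})^{2}=1$ and
$1+y_{i}+y_{j}=(1+y_{i})(1+y_{j})(1+y_{i}y_{j})$.
Therefore
\begin{equation*}
w(f^{*}\Sym^{2}E_{\sigma})=\prod_{i<j}(1+y_{i}+y_{j})=\prod_{j}(1+y_{j})\prod_{i<j}(1+y_{i}y_{j}).
\end{equation*}
We now multiply over $\sigma\in I$.
The factors $1+y_{j}$ cancel because $\alpha_{j}\in P$.
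By \eqref{eqn: tangent} we are left with
\begin{equation*}
f^{*}w(M')=\prod_{i<j}\bigl(1+(\alpha_{i}\cdot\alpha_{j})u_{i}u_{j}\bigr)=\prod_{i=1}^{m}(1+u_{2i-1}u_{2i}).
\end{equation*}
By the K\"unneth formula, this has a nonzero term in each of the degrees $4,8,\dots,4m$.
\end{proof}


\section{The special linear group}\label{sec: SL}

In this section we prove Theorem \ref{thm: SL}.
We write $\G(N)<\SL_{n}(\Z)$ for the principal congruence subgroup of level $N$,
and $V$ for the flat bundle with fiber $\R^{n}$.
Homology groups in this section have integral coefficients.
The tangent space of $\SL_{n}(\R)/\SO(n)$ is the space of traceless symmetric matrices,
so for $M$ as in the theorem we have
\begin{equation}\label{eqn: tangent SL}
TM\oplus\R\simeq\Sym^{2}V.
\end{equation}

\subsection{The classes that vanish}\label{ssec: SL vanishing}

The following is a standard use of the torus bundle attached to $V$.

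\begin{lemma}\label{lem: torus}
We have $w(V)=1$ on $B\G(4)$.
\end{lemma}

\begin{proof}
Let $\pi\colon T\to B\G(4)$ be the bundle with fiber $\R^{n}/\Z^{n}$.
Its vertical tangent bundle is $\pi^{*}V$.
Reduction modulo $4$ defines a homomorphism $\pi_{1}(T)=\Z^{n}\rtimes\G(4)\to(\Z/4)^{n}$.
Let $t_{1},\dots,t_{n}\in H^{1}(T)$ be its coordinates modulo $2$, and put $t=t_{1}\cdots t_{n}$.
Then $\Sq^{1}t_{i}=0$, so the total Steenrod square fixes $t$.
Moreover $\pi_{!}t=1$.
Wu's formula for the fiber integral gives
\begin{equation*}
1=\Sq(\pi_{!}t)=\pi_{!}\bigl(\Sq(t)\cdot\pi^{*}w(V)^{-1}\bigr)=w(V)^{-1}. \qedhere
\end{equation*}
\end{proof}

By the splitting principle, $w(\Sym^{2}V)=1$ on $B\G(4)$ as well.
Since $M$ has the homotopy type of a finite complex,
the complexifications of $V$ and $\Sym^{2}V$ are trivial on a finite cover by \cite{DS}.
There their integral Pontryagin classes vanish.
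In view of \eqref{eqn: tangent SL}, the last assertion of Theorem \ref{thm: SL} follows.

\subsection{A symbol in $K_{3}(\Z)$}\label{ssec: symbol}

Let $A$ be $\Z$ or $\Z/N$, and $\St_{n}(A)$ its Steinberg group.
We take $n$ so large that the following known facts hold.
The bound on $n$ does not depend on $N$.
\begin{itemize}
\item[(a)] $\St_{n}(A)$ is the universal central extension of $\SL_{n}(A)$, with kernel $K_{2}(A)$.
Its $H_{1}$ and $H_{2}$ vanish, and $H_{3}(\St_{n}(A))\simeq K_{3}(A)$ naturally in $A$.
This follows from \cite{Mn} \S 5 and stability for rings of stable rank $\leq 2$ (\cite{Sus1}).
\item[(b)] $K_{2}(\Z)\simeq\Z/2$, and $\St_{n}(\Z)$ is the preimage of $\SL_{n}(\Z)$
in the universal cover of $\SL_{n}(\R)$ (\cite{Mn} \S 10).
The map $K_{2}(\Z)\to K_{2}(\Z/N)$ is an isomorphism if $4\mid N$, and $K_{2}(\Z/N)=0$ if $N$ is odd (\cite{DeSt}).
\item[(c)] $K_{3}(\Z)\simeq\Z/48$ (\cite{LS}).
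Its element of order $2$ is $z=\{-1,-1,-1\}$,
the image of $\eta^{3}$ under Quillen's injection $\pi_{3}^{s}\to K_{3}(\Z)$ (see \cite{We} \S VI.2).
\item[(d)] $H_{3}(\G(N))$ is finite (\cite{Bo}).
\end{itemize}

We write $S=\St_{n}(\Z)$ and regard $z$ as an element of $H_{3}(S)$.
By (b), $V$ has a spin structure on $BS$. Let $\lambda\in H^{4}(S;\Z)$ be its class $p_{1}/2$.
Since $V$ is flat, $\lambda$ vanishes rationally.
By the universal coefficient theorem it is an element
\begin{equation*}
\chi\in\mathrm{Ext}(H_{3}(S),\Z)=\mathrm{Hom}(H_{3}(S),\Q/\Z).
\end{equation*}
This description is compatible with restriction to any subgroup whose $H_{3}$ is finite.

\begin{lemma}\label{lem: detect}
We have $\chi(z)=1/2$.
\end{lemma}

\begin{proof}
The quaternion group $Q_{8}$ acts by left multiplication on the integral quaternions $\Z^{4}$,
and hence on $\Z^{n}=\Z^{4}\oplus\Z^{n-4}$.
The real representation extends to the simply connected group $\mathrm{SU}(2)$.
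By (b), this gives a lift $Q_{8}\to S$ under which $\lambda$ pulls back to $-c_{2}(\C^{2})$.
Since $Q_{8}$ acts freely on the unit sphere of $\C^{2}$, this class generates $H^{4}(Q_{8};\Z)\simeq\Z/8$.
So the pullback of $\chi$ to $H_{3}(Q_{8})\simeq\Z/8$ is injective.
Thus $\chi$ is nonzero on some element of order $2$ of $H_{3}(S)$, and by (c) the only such element is $z$.
\end{proof}

\begin{lemma}\label{lem: dies}
The image of $z$ in $K_{3}(\Z/N)$ is zero for every $N$.
\end{lemma}

\begin{proof}
We may assume that $N$ is a prime power.
If it is odd, $\{-1,-1\}$ is already zero by (b).
Let $A=\Z/2^{r}$ and $B=A[\zeta]/(\zeta^{2}+\zeta+1)$.
The units $-\zeta$ and $-\zeta^{2}$ have sum $1$, so the Steinberg relation gives
\begin{equation*}
\{-1,-1\}=\{(-\zeta)^{3},(-\zeta^{2})^{3}\}=9\{-\zeta,-\zeta^{2}\}=0
\end{equation*}
in $K_{2}(B)$.
The extension $B/A$ is unramified, so $-1$ is the norm of some $\beta\in B^{\times}$.
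By the projection formula, $\{-1,-1,-1\}\in K_{3}(A)$ is the transfer of $\{-1,-1,\beta\}=0$.
\end{proof}

\subsection{Congruence subgroups}\label{ssec: congruence}

Let $4\mid N$.
By (a) and (b), the kernel of $S\to\St_{n}(\Z/N)$ maps isomorphically onto $\G(N)$.
In this way we view $\G(N)$ as a normal subgroup of $S$.

We need the following case of a theorem of Iwasa (\cite{Iw} \S 1.1).
It applies because the powers of an ideal of $\Z$ form a Tor-unital pro ring (\cite{Mo}).
\begin{itemize}
\item[(e)] Let $n\geq 2q+1$. For every $r\geq 1$ there is $r'\geq r$ such that $\SL_{n}(\Z)$ acts trivially
on the image of $H_{q}(\G(N^{r'}))\to H_{q}(\G(N^{r}))$.
\end{itemize}

\begin{proposition}\label{prop: carried}
The class $z$ lies in the image of $H_{3}(\G(N))\to H_{3}(S)$.
\end{proposition}

\begin{proof}
Put $S_{r}=\St_{n}(\Z/N^{r})$ and consider the Hochschild--Serre spectral sequences
\begin{equation*}
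E^{2}_{p,q}(r)=H_{p}(S_{r};H_{q}(\G(N^{r})))\Rightarrow H_{p+q}(S).
\end{equation*}
They define filtrations $F_{0}(r)\subset F_{1}(r)\subset F_{2}(r)\subset H_{3}(S)$.
Here $F_{0}(r)$ is the image of $H_{3}(\G(N^{r}))$, and $F_{2}(r)$ is the kernel of $H_{3}(S)\to H_{3}(S_{r})$.
By (a) and Lemma \ref{lem: dies}, we have $z\in F_{2}(r)$ for every $r$.

Given $r$, choose $r'$ as in (e) for both $q=1$ and $q=2$.
For $(p,q)=(2,1)$ and $(1,2)$, the map $E^{2}_{p,q}(r')\to E^{2}_{p,q}(r)$
factors through $H_{p}$ of $S_{r}$ with coefficients in a trivial module.
This group is zero because $H_{1}(S_{r})=H_{2}(S_{r})=0$.
Hence the maps on $E^{\infty}_{2,1}$ and $E^{\infty}_{1,2}$ are zero, which means that
\begin{equation*}
F_{2}(r')\subset F_{1}(r), \qquad F_{1}(r')\subset F_{0}(r).
\end{equation*}
Starting from $r=1$ and applying this twice, we find $r'$ and $r''$ with
$z\in F_{2}(r'')\subset F_{1}(r')\subset F_{0}(1)$.
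\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: SL}]
It remains to prove (1) and (2).
By Lemma \ref{lem: detect} and Proposition \ref{prop: carried},
no odd multiple of $\chi$ vanishes on $H_{3}(\G(N))$.
By (d) it follows that
\begin{equation}\label{eqn: odd multiples}
c\lambda\neq 0 \ \textrm{ in } H^{4}(\G(N);\Z) \quad \textrm{whenever $c$ is odd and } 4\mid N.
\end{equation}

The identity $\mathrm{ch}(\Sym^{2}V_{\C})=\frac{1}{2}\bigl(\mathrm{ch}(V_{\C})^{2}+\mathrm{ch}(\psi^{2}V_{\C})\bigr)$,
applied to the universal bundle, gives $p_{1}(\Sym^{2}V)=(n+2)p_{1}(V)$ rationally.
The classifying map of $V$ on $BS$ factors through $B\Spin(n)$, and $H^{4}(B\Spin(n);\Z)\simeq\Z$.
So $\Sym^{2}V$ has a spin structure on $BS$ with $p_{1}/2=(n+2)\lambda$.

Now suppose that $V$ is string on $B\G$, or that $n$ is odd and $\Sym^{2}V$ is string on $B\G$.
Two spin structures on a bundle differ by a class in $H^{1}(\,\cdot\,;\F)$, so they agree on a cover of degree $\leq 2$.
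By the congruence subgroup property of $\SL_{n}(\Z)$ (\cite{BMS}),
we can therefore find $\G(N)<\G$ with $4\mid N$
on which the given spin structure agrees with the one coming from $S$.
Then $\lambda$, respectively $(n+2)\lambda$, vanishes on $\G(N)$, contrary to \eqref{eqn: odd multiples}.
This gives (1), and by \eqref{eqn: tangent SL} also (2).
\end{proof}


\end{document}
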